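# The Griffiths group of every Calabi–Yau threefold has infinite rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective complex threefold with trivial canonical bundle. We prove that its group of homologically trivial one-cycles modulo algebraic equivalence has infinite rank. There is no genericity hypothesis: $X$ may be rigid or defined over a number field.

## Introduction

For a smooth projective variety $X$ over an algebraically closed field of characteristic zero, let $\mathrm{Griff}^2(X)$ be the group of homologically trivial codimension-two cycles modulo algebraic equivalence.

**Previous results.** Griffiths [Gr] showed that $\mathrm{Griff}^2(X)\otimes\mathbb Q\neq0$ for a very general quintic threefold, and Clemens [Cl] showed that this space is infinite-dimensional. The strongest general result is due to Voisin [V1]. She proved infinite-dimensionality for a *very general deformation* of a *non-rigid* Calabi–Yau threefold. Nori [No] and Bardelli [Ba] proved it for a very general abelian threefold.

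These proofs deform $X$. They give no information about a specified member of the family, or about rigid threefolds. Over $\overline{\mathbb Q}$, infinite rank was known for threefolds with special explicit cycles. Examples are Schoen's elliptic modular threefold [Sc] and, in recent work of Shnidman and Sweeting [SS, §13], cubes of certain non-CM elliptic curves. To my knowledge, even the nonvanishing of $\mathrm{Griff}^2\otimes\mathbb Q$ was open for an arbitrary smooth quintic, an arbitrary rigid Calabi–Yau threefold, and an arbitrary abelian threefold.

**Theorem A.** *Let $X$ be any smooth connected projective complex threefold with $K_X\simeq\mathcal O_X$. Then $\mathrm{Griff}^2(X)\otimes\mathbb Q$ is infinite-dimensional.*

This covers all Calabi–Yau threefolds, all abelian threefolds, and all products of a projective K3 surface with an elliptic curve.

**Corollary.** *The same conclusion holds over $\overline{\mathbb Q}$ when $X$ is defined there. It also holds for every smooth projective complex variety admitting a dominant rational map to $X$.*

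Fix a nowhere vanishing $3$-form $\Omega$ on $X$. Suppose $(X,\Omega)$ is defined over $\mathbb Q_p$ and $X$ has good reduction. Evaluating the $p$-adic Abel–Jacobi map on $\Omega$ gives a homomorphism (see §4)
$$a:\mathrm{Griff}^2(X_{\overline{\mathbb Q}_p})\otimes\mathbb Q\longrightarrow\overline{\mathbb Q}_p .$$
It sends cycles defined over a finite extension $L/\mathbb Q_p$ into $L$. We normalize the valuation by $v_p(p)=1$. Theorem A follows from the next result.

**Theorem B.** *Let $k\subset\mathbb C$ be a finitely generated field of definition of $(X,\Omega)$. There is a constant $c$ such that, for infinitely many primes $p$, there are an embedding $k\hookrightarrow\mathbb Q_p$ of good reduction and a class $z\in\mathrm{Griff}^2(X_{\overline{\mathbb Q}_p})\otimes\mathbb Q$ with*
$$0<v_p(a(z))\le \frac{c}{p-1}.$$

**Method.** We start from the idea of Benoist's work on the period-index problem [Be]. To solve a problem on a fixed variety, one moves an auxiliary surface and uses the density of Noether–Lefschetz loci to select a surface carrying a suitable divisor. The density criterion is due to Green. On Calabi–Yau threefolds it was verified and exploited by Voisin [V1, V2].

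Here the Noether–Lefschetz points are critical points of a potential function. Density lets us choose one outside an exceptional algebraic set (§§1–2). For suitable $p$, its $p$-adic residue disc contains another Noether–Lefschetz point, which is tamely ramified. The difference of the two critical values is an Abel–Jacobi invariant (§4). Having avoided the exceptional set, we can show that this difference has fractional valuation (§5).

The ramified points are analogues of Gross's quasi-canonical lifts. Their use is inspired by work on Heegner cycles [Sc, BDP]. The potential is the holomorphic Chern–Simons functional considered by Donaldson–Thomas, Clemens and Voisin.

## 1. Noether–Lefschetz loci as critical loci

Let $\mathcal L$ be very ample on $X$. Let $B\subset|\mathcal L|$ parametrize the smooth surfaces $S_b$, and put $m=\dim B\ge3$.

The vanishing cohomology of $S_b$ is the orthogonal complement of $H^2(X)$ in $H^2(S_b)$. It is also the kernel of the Gysin map to $H^4(X)$. It forms a variation of Hodge structure on $B$. Write $(\mathcal H,\nabla)$ for its algebraic de Rham bundle, $r$ for its rank, and $\langle\ ,\ \rangle$ for the intersection form. The Hodge filtration satisfies $F^1=(F^2)^\perp$.

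The groups $H^3_{dR}(X,S_b)$ form a bundle $\mathcal M$ with connection. There is a horizontal exact sequence
$$0\to\mathcal H\to\mathcal M\to H^3_{dR}(X)\otimes\mathcal O_B .$$
The form $\Omega$ defines a section $e$ of $F^3\mathcal M$ whose image on the right is flat. Hence
$$\omega:=\nabla e$$
is a closed $\mathcal H$-valued $1$-form.

Let $u\in T_bB\subset H^0(S_b,N_{S_b/X})$. Differentiating the integral of $\Omega$ over a chain with boundary on $S_b$ shows that $\omega(u)$ is, up to sign, the class of $(i_u\Omega)|_{S_b}$. The sequence $0\to K_X\to K_X(S_b)\to K_{S_b}\to0$ then shows that
$$\omega:T_B\xrightarrow{\ \sim\ }F^2 .$$

For $\lambda\in F^1_b$, put
$$q_\lambda(u,v)=\langle\lambda,\nabla_u(\omega(v))\rangle .$$
This is a symmetric bilinear form on $T_bB$. By Griffiths transversality, it depends only on $\lambda$ modulo $F^2_b$. Call $\lambda$ *nondegenerate* if $q_\lambda$ is.

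We use three known results.

**(V)** *If $\mathcal L$ is a sufficiently high power of a very ample bundle, then $F^1_b$ contains a nondegenerate class for some $b$.* This is due to Voisin [V2, §2] when $H^2(X,\mathcal O_X)=0$, and to Totaro [To, proof of Proposition 5.3] in general. We fix such an $\mathcal L$.

**(D)** *The monodromy group of the vanishing cohomology is either finite or Zariski dense in the orthogonal group* [De, §4.4].

**(A)** *For a polarized integral variation of Hodge structure on a smooth connected quasi-projective variety, the connected algebraic monodromy group is a normal subgroup of the generic Mumford–Tate group* [An, Theorem 1]. *If the monodromy is finite, the Hodge filtration is flat* [Sm, §7].

By (V), our Hodge filtration is not flat. By (D) and (A), the weight-zero twist of the vanishing cohomology therefore has Mumford–Tate group $SO$ at a very general point of $B$. We call such points *Hodge generic*. Since $r>2m\ge6$, the Lie algebra $\mathfrak{so}_r(\mathbb C)$ is simple.

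Choose local coordinates $t=(t_1,\dots,t_m)$ centred at $b$, and write $\omega=\sum\omega_j\,dt_j$. For $\nu\in\mathcal H_b$, let $\tilde\nu$ be the flat section through $\nu$. Define the *potential* $U_\nu$ by
$$U_\nu(0)=0,\qquad \partial_jU_\nu=\langle\tilde\nu,\omega_j\rangle. \tag{1}$$
It depends linearly on $\nu$. A point $t$ is critical for $U_\nu$ exactly when $\tilde\nu(t)\in F^1_t$. The Hessian there is $q_{\tilde\nu(t)}$.

**Lemma 1 (density).** *Every nonempty Zariski open set $B^\circ\subset B$ contains a point $b$ such that $S_b$ carries a line bundle whose class is vanishing and nondegenerate.*

*Proof.* Nondegeneracy defines a nonempty Zariski open subset of the total space of $F^1$. So there is a nondegenerate class $\lambda$ at some point of $B^\circ$. We may take $\lambda$ real of type $(1,1)$, since real classes are Zariski dense in $H^{1,1}$.

By the implicit function theorem, $U_\nu$ has a nondegenerate critical point in $B^\circ$ for every $\nu$ near $\lambda$. Take $\nu$ rational. At that critical point it is a Hodge class. The Lefschetz $(1,1)$ theorem applies to a multiple of it. ∎

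## 2. The exceptional set

Let $\lambda\in F^1_b$ be nondegenerate and let $\mu\in\mathcal H_b$. There is a unique germ $\tau_\mu(s)$ such that
$$\tau_\mu(0)=0,\qquad (\partial_jU_\lambda+s\,\partial_jU_\mu)(\tau_\mu(s))=0\quad(1\le j\le m). \tag{2}$$
Write
$$U_\mu(\tau_\mu(s))=\sum_{n\ge1}G_n(\mu)s^n. \tag{3}$$
Solving (2) recursively shows that each $G_n$ is a polynomial in $\mu$. The computation of $G_1,\dots,G_N$ uses only the terms of $U_\lambda$ and $U_\mu$ of degree at most $N+1$, and divides only by $\det q_\lambda$.

**Proposition 2.** *There is a nonempty Zariski open set $B^\circ\subset B$ with the following property. If $b\in B^\circ$, if $\lambda\in F^1_b$ is nondegenerate, and if $\mu\in\mathcal H_b\setminus F^1_b$, then $G_n(\mu)\ne0$ for some $n\ge2$.*

*Proof.* **Step 1: the condition is algebraic.** Let $Y$ be the variety of triples $(b,\lambda,\mu)$ with $\lambda\in F^1_b$ nondegenerate and $\mu\notin F^1_b$. For such a triple, define $u\in T_bB$ by
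$$q_\lambda(u,v)=-\langle\mu,\omega(v)\rangle\quad\text{for all }v\in T_bB,$$
and put
$$h(b,\lambda,\mu)=\langle\mu,\omega(u)\rangle=-q_\lambda(u,u).$$
Then $h$ is a regular function on $Y$.

In a flat trivialization of $\mathcal H$, the equations $\dot b=u$, $\dot\lambda=\mu$, $\dot\mu=0$ define a vector field $\xi$. It is tangent to $Y$ by the definition of $u$, and it is algebraic because $\nabla$ is. Its integral curves are $(\tau_\mu(s),\lambda+s\mu,\mu)$. Along such a curve, $h$ equals the derivative of (3).

Hence the triples with $G_n(\mu)=0$ for all $n\ge2$ form the Zariski closed set
$$Z=\{\xi h=\xi^2h=\cdots=0\}\subset Y .$$
The image of $Z$ in $B$ is constructible. It suffices to show that this image contains no Hodge generic point. Suppose to the contrary that $(b,\lambda,\mu)\in Z$ with $b$ Hodge generic.

**Step 2: a dimension bound.** Put $V=\mathcal H_b$ and $d=\dim SO(V)$. Let $\mathcal P\to B$ be the bundle of isometries $g:V\to\mathcal H_t$. Define
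$$T_1=\{(s,t,g)\in\mathbb A^1\times\mathcal P:\ (t,\,g(\lambda+s\mu),\,g\mu)\in Y\}.$$
Apart from open conditions, $T_1$ is cut out by the $m$ equations $\langle g(\lambda+s\mu),\omega_j(t)\rangle=0$. In a flat trivialization, their Jacobian with respect to $t$ is invertible. So $T_1$ is smooth of pure dimension $d+1$.

The pullback of $h$ is nonconstant on every component of $T_1$. To see this, fix $(s,t,g)\in T_1$ and write $\mathcal H_t=H^{2,0}\oplus H^{1,1}\oplus H^{0,2}$. The connected group $GL(H^{0,2})$ acts on $\mathcal H_t$ by isometries, dually on $H^{2,0}$ and trivially on $H^{1,1}$. Composing $g$ with these isometries keeps us in $T_1$ and leaves $q_{g(\lambda+s\mu)}$ unchanged. It moves the $(0,2)$-component of $g\mu$ through all nonzero vectors. Thus $u$ runs through all nonzero tangent vectors, and $h=-q(u,u)$ is not constant.

Let $g(s)$ be parallel transport along $\tau_\mu$. For $s$ in a small disc, put
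$$\zeta(s)=(s,\tau_\mu(s),g(s))\in T_1 .$$
By assumption, $h$ is constant along $\zeta$. The Zariski closure $T$ of $\zeta$ in $\mathbb A^1\times\mathcal P$ is therefore irreducible of dimension at most $d$.

**Step 3: the monodromy on $T$ is small.** This is a case of the Ax–Schanuel theorem of Blázquez-Sanz, Casale, Freitag and Nagloo [BCFN]. We include the argument, following their method.

On $\mathcal P$, the tautological isometry trivializes the pullback of $\mathcal H$. The connection form $\theta$ is an algebraic $\mathfrak{so}(V)$-valued $1$-form. Locally $\theta=\gamma^{-1}d\gamma$, where $\gamma\in O(V)$ is the matrix of $g$ in a flat trivialization.

Let $T^\circ$ be the dense open subset of the smooth locus of $T$ on which $\theta$ has maximal rank. For $x\in T^\circ$, put $\mathfrak h_x=\theta(T_xT)$. Since $\theta$ kills the nonzero vectors $\zeta'(s)$, we have $\dim\mathfrak h_x<\dim T\le d$.

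By the constant rank theorem, $\gamma$ locally maps $T^\circ$ onto a submanifold $\Sigma\subset O(V)$. Then
$$\mathfrak h_x=\gamma(x)^{-1}T_{\gamma(x)}\Sigma$$
depends locally only on $\gamma(x)$. Now $\gamma$ is constant along $\zeta$, and the image of any subdisc under $\zeta$ is Zariski dense in $T$. Since $x\mapsto\mathfrak h_x$ is algebraic, it is constant. Call its value $\mathfrak h$.

The equation $d\theta+\frac12[\theta,\theta]=0$ shows that $\mathfrak h$ is a Lie subalgebra of $\mathfrak{so}(V)$. If $\mathfrak h=0$, the monodromy on $T^\circ$ is trivial. Otherwise it lies in the normalizer of $\mathfrak h$ in $SO(V)$, which is a proper subgroup because $\mathfrak{so}(V)$ is simple. In both cases the monodromy lies in a proper algebraic subgroup of $SO(V)$.

**Step 4: contradiction.** Let $\widetilde T\to T$ be a projective resolution that is an isomorphism over $T^\circ$. Pull back the variation of Hodge structure to $\widetilde T$. Its monodromy is that on $T^\circ$. Its generic Mumford–Tate group is $SO(V)$, because $\widetilde T$ has a point above $b$.

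By (A) and Step 3, its connected algebraic monodromy group is trivial. So its Hodge filtration is flat. Therefore $F^1_{\tau_\mu(s)}$ is a constant subspace of $V$ for $s$ in some disc. It contains $\lambda+s\mu$ for all these $s$, so it contains $\mu$. This contradicts $\zeta(s)\in T_1$. ∎

## 3. Choice of the prime

By Lemma 1, we may fix a point $b$ in the set $B^\circ$ of Proposition 2, together with a line bundle $M$ on $S_b$ whose de Rham class $\lambda$ is vanishing and nondegenerate. Write $q$ for the matrix of $q_\lambda$.

In proving Theorem B we are free to enlarge the finitely generated field $k$. So assume that $\mathcal L$, $b$ and $M$ are defined over $k$. Fix a prime $\ell>2r$, and let $V_\ell$ be the $\ell$-adic vanishing cohomology of $S_b$. After a finite extension of $k$, its absolute Galois group acts trivially modulo $\ell$ on a stable lattice in $V_\ell(1)$.

On a Zariski neighbourhood of $b$ in $B_k$, choose étale coordinates $t_j$ vanishing at $b$. Choose also a basis of $\mathcal H$ in which
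$$\kappa:\nu\longmapsto(\langle\nu,\omega_j\rangle)_{1\le j\le m}$$
is projection onto the first $m$ coordinates. Then $F^1=\ker\kappa$ is spanned by the last $r-m$ basis vectors.

The polynomials $G_n$ have coefficients in $k$. By Proposition 2 and the Nullstellensatz, there are integers $N\ge2$ and $n_0\ge1$ such that
$$\mu_j^{n_0}\in(G_2,\dots,G_N)\qquad(1\le j\le m). \tag{4}$$

Spread out all these data over a smooth finitely generated $\mathbb Z$-algebra $A$ with fraction field $k$. After localizing $A$, we may assume the following.

- The threefold and the family of surfaces are smooth and projective.
- Their Hodge, de Rham and logarithmic de Rham cohomology modules are locally free and commute with base change.
- The orthogonal decomposition of the surface cohomology as $H^2_{dR}(X)\oplus\mathcal H$ holds integrally.
- The elements $\ell$, $(N+1)!$ and $\det q$ are units, and (4) holds in $A[\mu]$.

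In particular, for every homomorphism from $A$ to a field $\mathbb F$,
$$\mu\in\mathbb F^r,\ \ \kappa(\mu)\neq0\quad\Longrightarrow\quad G_n(\mu)\ne0\ \text{ for some }2\le n\le N. \tag{5}$$

**Lemma 3.** *For infinitely many primes $p$, there is an injection $A\hookrightarrow\mathbb Z_p$ for which Frobenius has unit trace on the crystalline vanishing cohomology of the reduction of $S_b$.*

*Proof.* We use the standard argument for ordinary primes, due to Ogus for abelian surfaces and used by Bogomolov–Zarhin for K3 surfaces.

For $x:A\to\mathbb F_p$, let $\mathrm{tr}_x$ be the trace of geometric Frobenius on $V_\ell$. It is the difference of the traces on $H^2(S_b)$ and $H^2(X)$. By the Weil conjectures it is an integer with $|\mathrm{tr}_x|\le rp$. By [KM] it equals the crystalline trace.

By our choice of $k$, we have $\mathrm{tr}_x/p\equiv r\pmod\ell$. If $p$ divides $\mathrm{tr}_x$, then $\mathrm{tr}_x/p$ is an integer in $[-r,r]$. Since $\ell>2r$, it equals $r$.

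Suppose this happens for all $x:A\to\mathbb F_p$ with $p$ large. Points with prime residue field have density one in $\operatorname{Spec}A$. By Chebotarev's theorem [Se, Chapter 9], the character of $V_\ell(1)$ is then identically $r$, so its semisimplification is trivial. Embed $k$ in a finite extension of $\mathbb Q_\ell$. The Hodge–Tate decomposition now forces $F^2_b=0$, whereas $\dim F^2_b=m$.

Thus, for infinitely many $p$, some $x:A\to\mathbb F_p$ has $p\nmid\mathrm{tr}_x$. Choose étale coordinates for $A/\mathbb Z$ near $x$. Send them to algebraically independent elements of $\mathbb Z_p$ with the prescribed residues. Hensel's lemma gives a lift $A\to\mathbb Z_p$ of $x$. It is injective because the coordinates form a transcendence basis of $k$. ∎

For §§4–5, fix such an injection with $p\ge N+3$, and base change to $\mathbb Z_p$. Choose $\pi$ with
$$\pi^{p-1}=-p.$$

## 4. Critical values are Abel–Jacobi invariants

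Put $E=H^3(X_{\overline{\mathbb Q}_p},\mathbb Q_p(2))$, and let $L/\mathbb Q_p$ be finite. A homologically trivial one-cycle $z$ on $X_L$ has an Abel–Jacobi class $AJ(z)\in H^1(L,E)$. The corresponding extension occurs in the cohomology of $X\setminus|z|$, so it is de Rham.

The representation $E\simeq E^\vee(1)$ is crystalline of weight $-1$. Hence $H^1_e=H^1_g$, and the Bloch–Kato exponential identifies this group with $H^3_{dR}(X_L)/F^2$ [BK, Corollary 3.8.4]. Write $\log$ for its inverse, and define
$$a(z)=\langle\log AJ(z),\Omega\rangle\in L .$$
This is additive and compatible with extension of $L$.

It vanishes on algebraically trivial cycles. Indeed, after extending $L$, such a cycle is a sum of images, under correspondences, of degree-zero divisors on smooth projective curves. The Abel–Jacobi class of such a divisor is an exponential [BK, Example 3.10.1]. By functoriality, $\log AJ(z)$ lies in $F^1H^3_{dR}/F^2$, which is orthogonal to $\Omega\in F^3$. So $a$ factors through the Griffiths group.

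Now let $L$ be finite and unramified over $\mathbb Q_p(\pi)$. For $t\in(\pi\mathcal O_L)^m$, the pairs $(X,S_t)$ over $\mathcal O_L$ all have the same special fibre. We use the following standard facts.

**(C1)** *The de Rham cohomology of $S_t$ and of $X\setminus S_t$ is identified with the crystalline, respectively logarithmic crystalline, cohomology of the special fibre, tensored with $L$. The identifications at $0$ and at $t$ differ by the Taylor series of the Gauss–Manin connection* [BO; Ka, §6].

**(C2)** *The $p$-adic étale cohomology of these varieties is crystalline, and its filtered Frobenius module is given by (C1) and the Hodge filtration. This comparison respects Gysin sequences and cycle classes* [Fa; Ya; DN].

**(C3)** *If the crystalline class of a line bundle on the special fibre of $S_t$ lies in $F^1H^2_{dR}(S_t)$, then some $p$-power of the bundle lifts to $S_t$* [BO, Theorem 3.8].

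**Proposition 4.** *If $t\in(\pi\mathcal O_L)^m$ is a critical point of $U_\lambda$, then $U_\lambda(t)=a(z)$ for some homologically trivial one-cycle $z$ on $X_L$ with rational coefficients.*

*Proof.* Since $t$ is critical, $\tilde\lambda(t)\in F^1_t$. By (C1) and (C3), this is the class of a $\mathbb Q$-divisor $z_t$ on $S_t$. The class is vanishing, so $z_t$ is homologically trivial on $X$.

Consider the residue sequence
$$0\to H^3(X)/\mathrm{im}\,H^1(S_t)(-1)\to H^3(X\setminus S_t)\to H^2(S_t)_{\rm van}(-1)\to0. \tag{6}$$
In crystalline cohomology, its outer terms have weights $3$ and $4$. So $\lambda$ has a unique lift $\eta$ on which Frobenius acts by $p^2$. This lift depends only on the special fibre. Its de Rham realization at $t$ is the parallel transport $\tilde\eta(t)$.

Choose a second lift $\eta_t^F\in F^2H^3_{dR}(X\setminus S_t)$ of the class of $z_t$. Modulo the Gysin image of $H^1(S_t)$, the class $AJ(z_t)$ is the extension obtained by twisting the étale version of (6) by $\mathbb Q_p(2)$ and pulling back along $[z_t]$.

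The logarithm of a crystalline extension is the difference between a lift in the Hodge filtration and the Frobenius-invariant lift; see [BDP, §3.3]. By (C2), we get
$$\log AJ(z_t)\equiv\pm\big(\eta_t^F-\tilde\eta(t)\big)$$
modulo the Gysin image. That image is orthogonal to $\Omega$.

We now use the duality between $H^3_{dR}(X\setminus S_t)$ and $\mathcal M_t=H^3_{dR}(X,S_t)$. The class $e(t)$ lifts $\Omega$ and lies in $F^3$, so it pairs to zero with $\eta_t^F$. Consequently
$$a(z_t)=\pm\langle\tilde\eta(t),e(t)\rangle,$$
with a sign independent of $t$. This also applies to the critical point $0$.

Finally,
$$d\langle\tilde\eta,e\rangle=\langle\tilde\eta,\omega\rangle=\pm\langle\tilde\lambda,\omega\rangle=\pm\, dU_\lambda,$$
because the residue map is dual to $\mathcal H\to\mathcal M$. Hence $a(z_t-z_0)=\pm U_\lambda(t)$. ∎

## 5. A ramified critical value

**Proposition 5.** *There are a finite unramified extension $L/\mathbb Q_p(\pi)$ and a critical point $t\in(\pi\mathcal O_L)^m$ of $U_\lambda$ such that*
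$$0<v_p(U_\lambda(t))\le\frac{N+1}{p-1}.$$

*Proof.* Put $R=\mathbb Z_p[[t_1,\dots,t_m]]$ and $\mathfrak m=(t_1,\dots,t_m)$. Let
$$\mathcal D=\Big\{\sum_I a_I\frac{t^I}{I!}\ :\ a_I\in\mathbb Z_p,\ a_I\to0\Big\}.$$
This ring contains $R$ and the elements $y_i=t_i^p/p$, and it is stable under differentiation. Since $\pi^n/n!$ is integral, substituting $t=\pi x$ maps $\mathcal D$ into the ring $\mathbb Z_p[\pi]\langle x\rangle$ of restricted power series.

**Step 1: the Frobenius equation.** Identify $\mathcal H\otimes R$ with $R^r$ using our basis. Let $\Phi(t)$ be the matrix of crystalline Frobenius for the lift $t_i\mapsto t_i^p$. Frobenius is horizontal and kills $F^1$ modulo $p$. So the last $r-m$ columns of $\Phi$ are divisible by $p$.

Let $C\in M_m(\mathbb F_p)$ be the reduction of the upper left block of $\Phi(0)$. Then
$$\kappa\,\Phi(0)\equiv C\kappa\pmod p .$$
By Lemma 3, $C$ has nonzero trace, so it is not nilpotent.

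The connection is defined over $R$, so $\tilde\lambda=\sum c_It^I/I!$ with $c_I\in\mathbb Z_p^r$ and $c_0=\lambda$. Since $\lambda$ is a Chern class, $\Phi(0)\lambda=p\lambda$. By uniqueness of flat sections,
$$\tilde\lambda(t)=p^{-1}\Phi(t)\,\tilde\lambda(t_1^p,\dots,t_m^p).$$
Now $v_p\big((pI)!/(p\cdot I!)\big)=|I|-1$. So the terms on the right with $|I|\ge2$ sum to an element of $p\mathcal D^r$. Writing $\epsilon_i$ for the $i$-th unit vector, we obtain
$$\tilde\lambda\equiv\alpha+\sum_i y_i\beta_i\pmod{p\mathcal D^r},\qquad \alpha=p^{-1}\Phi(t)\lambda,\quad \beta_i=\Phi(t)c_{\epsilon_i}. \tag{7}$$
Both $\alpha$ and $\beta_i$ lie in $R^r$; for $\alpha$ this uses $\kappa(\lambda)=0$. We note two further properties.

- The series $\alpha$ agrees with $\tilde\lambda$ in degrees less than $p$.
- Each $\beta_i$ is flat modulo $p$, because Frobenius is horizontal and $d(t_j^p)\equiv0\pmod p$.

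**Step 2: a new critical point.** Let $f=\kappa(\tilde\lambda)\in\mathcal D^m$ be the gradient of $U_\lambda$. It has no constant term, and its linear part is $qt$. In particular $\kappa(c_{\epsilon_i})=q\epsilon_i$.

Substituting $t=\pi x$ gives $y_i=-\pi x_i^p$. Put $x^{(p)}=(x_1^p,\dots,x_m^p)$. By (7), $f(\pi x)/\pi$ has integral coefficients, and
$$f(\pi x)/\pi\equiv qx-Cq\,x^{(p)}\pmod\pi. \tag{8}$$

The matrix $C$ has entries in $\mathbb F_p$ and is not nilpotent. So the Frobenius-semilinear map $w\mapsto Cw^{(p)}$ on $\overline{\mathbb F}_p^{\,m}$ is bijective on a nonzero subspace. By Lang's theorem it has a nonzero fixed vector $w$. Then $\bar x=q^{-1}w$ is a nonzero zero of (8), defined over some finite field $\mathbb F$.

Let $L/\mathbb Q_p(\pi)$ be unramified with residue field $\mathbb F$. The Jacobian of (8) is the invertible matrix $q$. By Hensel's lemma, $\bar x$ lifts to $x\in\mathcal O_L^m$ with $f(\pi x)=0$.

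**Step 3: the potential modulo $p$.** Write a multi-index as $I=J+pK$ with $0\le J_i<p$, and call $|K|$ its *level*. If $|K|\le2$, then $t^Jy^K$ is a unit multiple of $t^I/I!$. Also $t_i^p\in p\mathcal D$. So by (7), each $f_j$ involves modulo $p\mathcal D$ only divided monomials of level at most $1$.

The coefficient of $t^{I}/I!$ in $U_\lambda$ equals that of $t^{I-\epsilon_j}/(I-\epsilon_j)!$ in $f_j$ whenever $I_j>0$. Hence $U_\lambda\in\mathcal D$. Moreover, this coefficient is divisible by $p$ unless $I$ has level at most $1$, or $I=pK$ with $|K|=2$. Thus
$$U_\lambda\equiv W_0(t)+\sum_i y_iW_i(t)+Q(y)\pmod{p\mathcal D}. \tag{9}$$
Here $W_0,\dots,W_m\in\mathbb Z_p[t]$ have degree less than $p$ in each variable, $W_0(0)=0$, and $Q$ is a quadratic form over $\mathbb Z_p$.

For $\nu\in\mathbb Z_p^r$, the terms of $U_\nu$ of degree less than $p$ are integral. Let $\bar U_\nu$ be their reduction modulo $p$, and extend this notation linearly to $\nu\in\mathbb F^r$. A flat section in characteristic $p$ is determined in degrees less than $p$ by its value at $0$. The two properties in Step 1 therefore give
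$$\kappa_j(\alpha)\equiv\partial_j\bar U_\lambda,\qquad \kappa_j(\beta_i)\equiv\partial_j\bar U_{\beta_i(0)}\pmod{(p,\mathfrak m^{p-1})}. \tag{10}$$

Differentiate (9), using $\partial_jy_i=\delta_{ij}t_j^{p-1}$. Compare with (7) the coefficients of $t^J$ and $y_it^J$ for $|J|\le p-2$. This gives $\partial_jW_0\equiv\kappa_j(\alpha)$ and $\partial_jW_i\equiv\kappa_j(\beta_i)$ modulo $(p,\mathfrak m^{p-1})$. By (10) and Euler's identity,
$$W_0\equiv\bar U_\lambda,\qquad W_i\equiv W_i(0)+\bar U_{\beta_i(0)}\pmod{(p,\mathfrak m^{p})}. \tag{11}$$

**Step 4: evaluation.** Identify
$$\mathcal O_L/p=\mathbb F[s]/(s^{p-1}),\qquad \pi\mapsto s.$$
Let $\tau(s)=\bar xs+\cdots$ be the image of the critical point $\pi x$. In this ring $x_i^p=\bar x_i^p$. So $y_i$ evaluates to $-\bar x_i^p\,s$, which is *exactly linear* in $s$. Put
$$\mu=-\sum_i\bar x_i^p\,\beta_i(0)\in\mathbb F^r .$$

By (7) and (10), the equation $f(\pi x)=0$ gives
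$$(\partial_j\bar U_\lambda+s\,\partial_j\bar U_\mu)(\tau(s))\equiv0\pmod{s^{p-1}}. \tag{12}$$
This is equation (2) over $\mathbb F$. Its linear term reads $q\bar x+\kappa(\mu)=0$. Hence $\kappa(\mu)\ne0$.

By (9) and (11), the image of $U_\lambda(\pi x)$ is
$$\Psi(s)=\bar U_\lambda(\tau(s))+s\,\bar U_\mu(\tau(s))+d_1s+d_2s^2$$
for some $d_1,d_2\in\mathbb F$. In particular $\Psi(0)=0$. When we differentiate with respect to $s$, the terms containing $\tau'$ cancel by (12). This leaves
$$\Psi'(s)\equiv\bar U_\mu(\tau(s))+d_1+2d_2s\pmod{s^{p-2}}.$$

Recall that $N\le p-3$, and that the recursion defining $G_2,\dots,G_N$ commutes with reduction. So for $2\le n\le N$, the coefficient of $s^n$ in $\Psi'$ is $G_n(\mu)$. By (5), one of these coefficients is nonzero.

Therefore $\Psi$ vanishes at $0$ to an order between $1$ and $N+1$. Since $v_p(\pi)=1/(p-1)$, the proposition follows. ∎

## 6. Proofs of the main results

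*Proof of Theorem B.* The integer $N$ was chosen before $p$. Lemma 3 supplies infinitely many primes $p\ge N+3$. For each of them, Propositions 4 and 5 give the required class, with $c=N+1$. ∎

*Proof of Theorem A.* Suppose finitely many cycles span $\mathrm{Griff}^2(X)\otimes\mathbb Q$. Choose a finitely generated field $k\subset\mathbb C$ over which these cycles, $X$ and $\Omega$ are defined. Apply Theorem B with $p-1>c$.

The embedding $k\hookrightarrow\mathbb Q_p$ extends to a field isomorphism $\mathbb C\simeq\overline{\mathbb Q}_p$. Hence $\mathrm{Griff}^2(X_{\overline{\mathbb Q}_p})\otimes\mathbb Q$ is spanned by cycles defined over $\mathbb Q_p$, and $a$ takes all its values in $\mathbb Q_p$. But Theorem B gives a value whose valuation lies strictly between $0$ and $1$. This is a contradiction. ∎

*Proof of the Corollary.* The Griffiths group does not change under extension of algebraically closed fields of characteristic zero. This gives the first assertion.

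For the second, let $Y\dashrightarrow X$ be dominant. Blow-ups along smooth centres do not change $\mathrm{Griff}^2\otimes\mathbb Q$, so we may assume that the map is a morphism $\varphi$. Let $H$ be ample on $Y$. Then $\varphi_*(H^{\dim Y-3}\cdot\varphi^*z)$ is a fixed positive multiple of $z$. So $\varphi^*$ is injective on $\mathrm{Griff}^2\otimes\mathbb Q$. ∎
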